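# The exact size of the Kolmogorov set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=K(y)+\varepsilon P(y,x)$ be real-analytic, with $\det K_{yy}\ne0$. The complement of the Kolmogorov set is known to have measure $O(\sqrt\varepsilon)$. We prove that it coincides with an explicit union of pendulum islands, up to a set of measure $\varepsilon|\log\varepsilon|^c$. This gives an asymptotic formula for its measure, with the exact coefficient of $\sqrt\varepsilon$. Neither convexity nor genericity is assumed, and the remainder cannot be improved to $O(\varepsilon)$. We also show that secondary tori fill the islands, up to measure $o(\sqrt\varepsilon)$ for all small $\varepsilon$, and up to measure $\varepsilon|\log\varepsilon|^c$ for $\varepsilon$ outside a very thin set.

## 1 Introduction

The stability problem of celestial mechanics led Poincaré to study small perturbations of integrable Hamiltonian systems. Kolmogorov, Arnold and Moser [Ko, A63, Mo] showed that most invariant tori of a non-degenerate system survive such a perturbation. The surviving tori are graphs over the angles and are called *primary*. Their union is the *Kolmogorov set*.

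Lazutkin, Neishtadt and Pöschel [La, Ne, P82] bounded the measure of its complement by $C\sqrt\varepsilon$. The constant was later made explicit, in terms of the Hamiltonian and of the geometry of the domain, by Biasco and Chierchia [BC18], in Koudjinan's thesis [Kou], and by Chierchia and Koudjinan [CK]. These bounds are sharp in the sense that the pendulum attains the exponent $1/2$. They do not say how large the complement is for a given system.

Resonances also create *secondary* tori, which are not graphs [MNT]. Arnold, Kozlov and Neishtadt [AKN] conjectured that, generically and for three or more degrees of freedom, the set left out by all tori has measure of order $\varepsilon$. Biasco and Chierchia [BC23] proved the upper bound $\varepsilon|\log\varepsilon|^c$ for $\frac12|y|^2+\varepsilon P(x)$ with $P$ generic. An extension to convex $K$ is outlined in [BBCZ], where perturbations depending on the actions are left open.

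Here we work under the hypotheses of [Kou], analyticity and $\det K_{yy}\neq0$, and replace the upper bound by an asymptotic formula.

### 1.1 Main results

**Measure estimate I** (Theorem 2.1 and Corollary 2.2). We identify the complement of the Kolmogorov set up to measure $\varepsilon|\log\varepsilon|^c$. Divided by $\sqrt\varepsilon$, Lebesgue measure on it converges to an explicit measure $\mathfrak m$ carried by the resonant hypersurfaces.

**Measure estimate II** (Theorem 2.3). For every $K$ and $P$ as above, secondary tori fill almost all of this complement.

**Measure estimate III** (Theorem 2.4). In an explicit example the remainder in the first estimate is at least of order $\varepsilon|\log\varepsilon|$.

### 1.2 Notations and set up

We write $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$ and $\mathbb T^d_s=\{|\operatorname{Im}x_j|<s\}$. The symbols $B_r$ and $D_r$ denote real and complex Euclidean $r$-neighbourhoods. We write $\operatorname{meas}$ for outer Lebesgue measure and $\mathcal H^{d-1}$ for surface measure. The set of primitive integer vectors, taken up to sign, is $\mathbb Z^d_*$.

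A *KAM torus* is an invariant, real-analytic, embedded Lagrangian torus on which the flow is analytically conjugate to a Diophantine linear flow. It is *primary* if it is the graph of an analytic function $y(x)$.

Throughout, $\varepsilon>0$ is small and
$$L=\log(1/\varepsilon),\qquad N=L^2,\qquad \Lambda=L^b .$$
The letter $C$ denotes constants that do not depend on $\varepsilon$, on $P$, on the resonance or on the point considered. We write $X\lesssim Y$ if $X\le L^cY$, where $c$ depends only on $d$ and not on $b$. The exponent $b=b(d)$ is fixed so large that $L^c/\Lambda\to0$ for each of the finitely many such $c$ below.

A quantity is *negligible* if it is uniformly $O(\varepsilon^m)$ for every $m$. A function is *tame* on a real set if it extends holomorphically to the $\varepsilon^C$-neighbourhood of that set and is bounded there by $\varepsilon^{-C}$.

### 1.3 General remarks

1. The pendulum width of a resonance is a classical heuristic; see [Ch]. The strategy of averaging at a simple resonance, passing to action-angle variables and applying KAM theory is that of [MNT, BC23]. Excluding invariant graphs by the rotation of tangent planes is a known idea of converse KAM theory; compare [A85, MMS]. The use of an extra parameter to gain non-degeneracy is in the spirit of Herman's method; see [BHS].

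2. Without convexity, $K_{yy}k\cdot k$ may be arbitrarily small on the resonance $k$. The islands are then much longer than $\sqrt\varepsilon$. Steps 1 and 3 of §4.1 handle this uniformly, through a variable radius and an anisotropic chart.

3. We do not determine the best exponent $c$, and our smallness threshold is not explicit. We do not know whether the exceptional values of $\varepsilon$ in Theorem 2.3(ii) really occur. The conjecture of [AKN] is not proved here.

## 2 The measure of the Kolmogorov set

### 2.1 Assumptions

Let $d\ge2$ and $r_0,s_0>0$, and let $\mathscr D\subset\mathbb R^d$ be a bounded domain. Let $H=K(y)+\varepsilon P(y,x)$, where $K$ and $P$ are real-analytic and have bounded holomorphic extensions to $D_{r_0}(\mathscr D)\times\mathbb T^d_{s_0}$. Normalize $|P|\le1$ there, and assume
$$\det K_{yy}\neq0\quad\text{on }\mathscr D .$$
Fix a compact set $\mathfrak D\subset\mathscr D$ and put $\mathcal M=\mathfrak D\times\mathbb T^d$. Inside $\mathscr D\times\mathbb T^d$, consider:

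- $\mathscr K_\varepsilon$, the union of the primary KAM tori;
- $\mathscr G_\varepsilon\supset\mathscr K_\varepsilon$, the union of all invariant $C^1$ Lagrangian graphs over $\mathbb T^d$;
- $\mathscr T_\varepsilon\supset\mathscr K_\varepsilon$, the union of all KAM tori.

Write $\omega=K_y$ and $P=\sum_l\hat P_l(y)\exp(il\cdot x)$. For $k\in\mathbb Z^d_*$ define
$$\nu_k=k/|k|,\qquad u_k=\omega\cdot\nu_k,\qquad a_k=K_{yy}\nu_k\cdot\nu_k,\qquad \Sigma_k=\{u_k=0\},$$
$$P_k(y,\theta)=\sum_{j\in\mathbb Z}\hat P_{jk}(y)\exp(ij\theta),\qquad W_k(y,\theta)=\max_{\theta'}\big(a_k(y)P_k(y,\theta')\big)-a_k(y)P_k(y,\theta).$$
The *islands* are the sets
$$\mathscr I_k=\{(y,x):\ u_k(y)^2<2\varepsilon W_k(y,k\cdot x)\},\qquad \mathscr I=\bigcup_k\mathscr I_k .$$
Finally, define the measure
$$\boxed{\ \mathfrak m=\sum_{k\in\mathbb Z^d_*}\frac{2\sqrt{2W_k(y,k\cdot x)}}{|K_{yy}(y)\nu_k|}\ \mathcal H^{d-1}|_{\Sigma_k}(dy)\,dx .\ }$$
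On compact sets, $W_k$ and its Lipschitz constant in $y$ are at most $C\exp(-s_0|k|)$. Hence $\mathfrak m$ is locally finite.

### 2.2 Statement of the Theorems

**Theorem 2.1.** *There are $c=c(d)$ and $\varepsilon_0>0$, both independent of $P$, such that for $0<\varepsilon<\varepsilon_0$,*
$$\operatorname{meas}\big(\mathcal M\setminus(\mathscr K_\varepsilon\cup\mathscr I)\big)\le\varepsilon L^c,\qquad \operatorname{meas}\big(\mathcal M\cap\mathscr I\cap\mathscr G_\varepsilon\big)\le\varepsilon L^c .$$

**Corollary 2.2.** *For every Lipschitz function $\chi$ with compact support in $\mathscr D\times\mathbb T^d$,*
$$\int_{(\mathscr D\times\mathbb T^d)\setminus\mathscr K_\varepsilon}\chi\,dy\,dx=\sqrt\varepsilon\int\chi\,d\mathfrak m+O(\varepsilon L^c).$$
*In particular, $\limsup_{\varepsilon\to0}\varepsilon^{-1/2}\operatorname{meas}(\mathcal M\setminus\mathscr K_\varepsilon)\le\mathfrak m(\mathcal M)$. If $\mathfrak m(\partial\mathfrak D\times\mathbb T^d)=0$, then*
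$$\lim_{\varepsilon\to0}\frac{\operatorname{meas}(\mathcal M\setminus\mathscr K_\varepsilon)}{\sqrt\varepsilon}=\mathfrak m(\mathcal M).$$

For $K=\frac12|y|^2$ and $P=\cos x_1$, the constant is $16(2\pi)^{d-1}\mathcal H^{d-1}(\mathfrak D\cap\{y_1=0\})$. In general there is a dichotomy. Either $\mathfrak m\ne0$, and the order is exactly $\sqrt\varepsilon$ near the support of $\mathfrak m$; or $\mathfrak m=0$, and it drops to $O(\varepsilon L^c)$. Since the tori may extend beyond $\mathfrak D$, as in [BC18], no boundary term appears.

**Theorem 2.3.** *Under the assumptions of §2.1, the following hold.*

(i) *$\operatorname{meas}(\mathcal M\setminus\mathscr T_\varepsilon)=o(\sqrt\varepsilon)$ as $\varepsilon\to0$.*

(ii) *$\operatorname{meas}(\mathcal M\setminus\mathscr T_\varepsilon)\le\varepsilon L^{c}$ for all small $\varepsilon$ outside a set $\mathcal E$. Here $c=c(d)$, and $\operatorname{meas}(\mathcal E\cap(0,t))=O(t^m)$ for every $m$.*

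(iii) *If $K$ is a quadratic form of any signature and $P=P(x)$, the bound in (ii) holds for all small $\varepsilon$.*

**Theorem 2.4.** *Let $H=y_1y_2+\varepsilon(\cos x_1+\cos x_2)$, and let $\mathfrak D$ be a neighbourhood of $0$. Then $\mathscr I=\emptyset$ and $\mathfrak m=0$, but for small $\varepsilon$,*
$$\operatorname{meas}(\mathcal M\setminus\mathscr G_\varepsilon)\ge\varepsilon L/C .$$
*Hence the errors in Theorem 2.1 and Corollary 2.2 cannot be replaced by $o(\varepsilon L)$.*

## 3 Some preliminary facts

We use the classical KAM theorem in the following form. It is [BC18, Theorem 1], together with the estimates on the embeddings given in its proof; see also [CK, Theorems 1 and 4].

**Theorem 3.1.** *For each $n\ge2$ there is $\kappa\ge1$ with the following property. Let $H_0(I)+R(I,\varphi)$ be real-analytic on $D_t(I_0)\times\mathbb T^n_s$, with $s\le1$. Put*
$$M=\sup\|H_0''\|,\qquad q=|\det H_0''(I_0)|/M^n>0,\qquad\sigma=\sup|R|/(Mt^2).$$
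*If $\sigma\le q^8s^{4n+4}/\kappa$, then primary KAM tori of slope at most $\kappa t\sqrt\sigma/s$ fill $B_{q^2t/\kappa}(I_0)\times\mathbb T^n$, up to measure $\kappa t^nq^{-5}s^{-3n-3}\sqrt\sigma$.*

We apply it when $H_0$ is tame, $|\det H_0''(I_0)|\ge\varepsilon^C$, and $R$ is negligible on an $\varepsilon^C$-neighbourhood. Then tori of negligible slope fill $B_{\varepsilon^{C'}}(I_0)\times\mathbb T^n$ up to negligible measure, for some $C'$.

The next lemma is a crude form of the resonant normal form of [P93]. The parameter $\lambda$ is needed only for Theorem 2.3.

**Lemma 3.2 (Averaging).** *Let $y_*\in\mathfrak D$ and $\sqrt{\Lambda\varepsilon}/L\le\rho\le C/L$. Let $k=0$, or let $k\in\mathbb Z^d_*$ with $|k|\le N$. Assume that $|l\cdot\omega|\ge\rho$ on $D_\rho(y_*)$ for all $l\in\mathbb Z^d\setminus\mathbb Zk$ with $|l|\le N$. Then there is a real-analytic symplectic map $\Psi$ on $D_{\rho/2}(y_*)\times\mathbb T^d_{s_0/2}$, holomorphic in $\lambda$ for $|\lambda-1|<\frac12$, such that*
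$$(K+\varepsilon\lambda^2P)\circ\Psi=K(y)+\varepsilon\lambda^2V(y,k\cdot x,\lambda)+R .$$
*Here $R$ is negligible and $|V-P_k|\lesssim\varepsilon/\rho^2$, where $P_0$ denotes the average of $P$. In the coordinates $(y/\rho,x)$, the $C^1$ distance from $\Psi$ to the identity is $\lesssim\varepsilon/\rho^2$.*

*Proof.* Let $[f]$ be the sum of the harmonics of $f$ in $\mathbb Zk$. It is an average over a subtorus, so $\sup|[f]|\le\sup|f|$. We perform $n=\lfloor L^{3/2}\rfloor$ steps, each reducing the radii by $\rho/4n$ and $s_0/4n$.

At step $j$ the Hamiltonian is $K+Z_j+R_j$, with $Z_j=[Z_j]$ and $|Z_j|\le C\varepsilon$. Initially $Z_0=0$. Let $R_j^>$ be the sum of the harmonics $l\notin\mathbb Zk$, $|l|>N$, of $R_j$. Solve
$$\omega\cdot S_x=R_j-[R_j]-R_j^>,$$
so that $|S|\lesssim|R_j|/\rho$. The time-one map of $S$, with the appropriate sign, gives $Z_{j+1}=Z_j+[R_j]$ and $R_{j+1}=R_j^>+R_j'$. By Cauchy estimates and the decay of Fourier coefficients,
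$$|R_j'|\lesssim\varepsilon\rho^{-2}|R_j|,\qquad|R_j^>|\lesssim\exp(-\sqrt L/C)\,|R_j| .$$
Hence $|R_{j+1}|\le|R_j|/2$, and $R_n$ is negligible. Since $[R_j^>]=0$, we have $|Z_n-[R_0]|\le\sum_j|R_j'|\lesssim\varepsilon^2/\rho^2$. The bound on $\Psi$ follows by summing the displacements and using Cauchy estimates. ∎

A Hamiltonian $H_0(y,k\cdot x)$ conserves the components of $y$ orthogonal to $k$. It therefore reduces to one degree of freedom, with angle $\theta=k\cdot x$.

**Lemma 3.3 (Action-angle variables).** *Let $k\in\mathbb Z^d_*$ and $|k|\le N$. Consider a closed reduced orbit of $H_0(y,k\cdot x,\lambda)$, at $\lambda=1$, lying over a fixed bounded set of actions. Assume that $H_0$ is tame along it and that the reduced gradient has modulus at least $\varepsilon^C$ on it. Then the period is at most $\varepsilon^{-C'}$. Near the corresponding $d$-torus, the action-angle map and its inverse are tame, jointly with $\lambda$.*

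*Proof.* Complete $k$ to a unimodular integer matrix with entries $\lesssim1$. This gives symplectic variables $(I_1,\hat I,\theta,\phi)$ in which $H_0$ does not depend on $\phi$.

By the analytic implicit function theorem, the orbit is a union of at most $\varepsilon^{-C'}$ arcs. Along each arc, the nearby level curves are graphs over $\theta$ or over $I_1$, and they are tame jointly with the energy, $\hat I$ and $\lambda$. Thus the primitives of $I_1d\theta$, $dt$ and $\partial_{\hat I}H_0\,dt$ along these curves are sums of at most $\varepsilon^{-C'}$ tame functions.

The Liouville–Arnold formulas express the action-angle variables through these primitives and their periods. The only division is by the period of the orbit, which lies between two powers of $\varepsilon$. So the map is tame. Its Jacobian is $1$, hence its inverse is tame too. ∎

Let $\ell$ be a Lagrangian plane with a basis whose $y$- and $x$-components form the matrices $\mathsf Y$ and $\mathsf X$. Put $\Theta(\ell)=\arg\det(\mathsf X+i\mathsf Y)\in\mathbb R/\pi\mathbb Z$. For a path of planes, let $\operatorname{rot}\ell$ be the total increment of $\Theta$.

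**Lemma 3.4 (Rotation of Lagrangian planes; compare [A85]).** *If $\ell_t$ and $\ell_t'$ are transverse for all $t$, then $|\operatorname{rot}\ell-\operatorname{rot}\ell'|<d\pi$. If they are transported by the same path of symplectic matrices, then $|\operatorname{rot}\ell-\operatorname{rot}\ell'|<2d\pi$.*

*Proof.* For transverse planes, write $\ell=\mathsf U\mathbb R^d$ and $\ell'=\mathsf U(\mathsf S+i)\mathbb R^d$, with $\mathsf U$ unitary and $\mathsf S$ real symmetric. The eigenvalues $s_j$ of $\mathsf S$ do not depend on the choice of $\mathsf U$. Hence $\sum_j\operatorname{arccot}s_j\in(0,d\pi)$ is a continuous lift of $\Theta(\ell')-\Theta(\ell)$. For the second claim, transport a third plane that is transverse to both. ∎

## 4 Proofs

### 4.1 Proof of Theorem 2.1

We discard a set of measure $\lesssim\Lambda\varepsilon$, and show that each remaining point $z_*$ satisfies one of the following.

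(A) $z_*\notin\mathscr I$, and $B_{\varepsilon^C}(z_*)\setminus\mathscr K_\varepsilon$ has negligible measure.

(B) $z_*\in\mathscr I$ and $z_*\notin\mathscr G_\varepsilon$.

This suffices, because the points of type (A) can be covered by $\varepsilon^{-C'}$ such balls.

**Step 1: The exceptional set.** Split $\mathfrak D$ into finitely many pieces. We may then assume that $\omega$ has a holomorphic inverse $\mathsf y$ on a ball $D_{10r_*}(\omega_0)$, with $r_*\le1$, and that $\mathfrak D\subset\mathsf y(B_{r_*}(\omega_0))$. We may also assume that $\mathsf y$ maps real points into $\mathscr D$ and that $K_{yy}^{\pm1}$ are bounded on its image.

Fix $k\in\mathbb Z^d_*$ with $|k|\le N$ such that $k^\perp$ meets $B_{2r_*}(\omega_0)$. Write $\nu=\nu_k$ and $\omega(y)=u\nu+w$, with $w\in k^\perp$. Define, as functions of $w$,
$$\bar y=\mathsf y(w),\qquad \bar a=a_k(\bar y),\qquad v^0(\theta)=\sum_{|j|\le N}\hat P_{jk}(\bar y)\exp(ij\theta).$$
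Let $\Gamma(w)$ be the set of real parts of the critical values of $v^0$ on $\mathbb C$. It has at most $2N$ elements, among them the real maximum and minimum of $v^0$.

Let $w_0$ be the projection of $\omega_0$ on $k^\perp$, and let $g$ be the Taylor polynomial of degree $\lfloor N\rfloor$ of $\bar a$ at $w_0$. Then $\bar a-g$ is negligible for complex $|w-w_0|\le4r_*$. For real $|w-w_0|\le r_*$, let $\varrho(w)$ be the largest $t\in[0,r_*]$ such that:

(a) $|l\cdot w|\ge Nt$ for all $l\in\mathbb Z^d\setminus\mathbb Zk$ with $|l|\le N$;

(b) $|g(w+\zeta)|\le2|g(w)|$ for all complex $\zeta$ with $k\cdot\zeta=0$ and $|\zeta|\le t$.

We claim that
$$\mathcal H^{d-1}\{w:\varrho(w)<t\}\lesssim t.\tag{1}$$
The projection of $l$ on $k^\perp$ has length at least $1/|k|$. So (a) fails only on $\lesssim1$ slabs, each of width at most $2N^2t$.

For (b), use orthonormal coordinates on $k^\perp$. A one-variable polynomial $f$ of degree at most $N$ satisfies $|f'|\le|f|/(2dt)$, except within distance $2dNt$ of its zeros. Apply this to every $\partial^\beta g$ on every coordinate line. Outside a set of measure $\lesssim t$ we obtain $|\partial^\beta g|\le(2dt)^{-|\beta|}|g|$ for all $\beta$. Taylor's formula then gives (b), and (1) follows.

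Put $r(w)=\varrho(w)/L$. Call $(y,x)\in\mathcal M$ *exceptional* if, for some $k$ as above and some $\gamma\in\Gamma(w)$,
$$|u|\le\sqrt{\Lambda\varepsilon}\qquad\text{and}\qquad\Big||u|-\sqrt{2\varepsilon\big(\bar a\,(\gamma-v^0(k\cdot x))\big)_+}\Big|\le\frac{\Lambda\varepsilon}{r(w)} .\tag{2}$$
Call it exceptional also if it belongs to some $\mathscr I_k$ with $|k|>N$. These last islands have negligible total measure.

For fixed $k,w,x$, the values of $u$ in (2) have measure $\lesssim\min(1,\Lambda\varepsilon/r)$. By (1), the integral of this bound in $w$ is $\lesssim\Lambda\varepsilon$. Hence the exceptional set has measure $\lesssim\Lambda\varepsilon$.

From now on, $z_*=(y_*,x_*)$ is not exceptional.

**Step 2: Non-resonant points.** Suppose that $|u_k(y_*)|>\sqrt{\Lambda\varepsilon}$ for all $|k|\le N$. Then $z_*\notin\mathscr I$. Apply Lemma 3.2 with $k=0$ and $\rho=\sqrt{\Lambda\varepsilon}/L$. The integrable part has Hessian $K_{yy}+O(\varepsilon/\rho^2)$, so Theorem 3.1 applies. Since $\Psi$ is $C^1$-close to the identity in the coordinates $(y/\rho,x)$, it maps the resulting tori to graphs. Thus (A) holds.

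**Step 3: The local model at a resonance.** Suppose now that $|u_k(y_*)|\le\sqrt{\Lambda\varepsilon}$ for some $|k|\le N$. The symbols $u,w,\varrho,r,\bar a,v^0$ will refer to $y_*$, and $\theta_*=k\cdot x_*$.

For $\gamma=\max v^0$ or $\gamma=\min v^0$, the square root in (2) vanishes. Therefore
$$|u|\,r>\Lambda\varepsilon,\qquad r>\sqrt{\Lambda\varepsilon}\ge|u| .$$
By (a), we have $|l\cdot\omega|\ge N\varrho/2$ on $D_{Cr}(y_*)$ for all $l\notin\mathbb Zk$ with $|l|\le N$. In particular, $z_*$ belongs to no island other than possibly $\mathscr I_k$. Define
$$A=|\bar a|+\frac{|u|}r,\qquad F=\frac u{Ar},\qquad\mu=\frac\varepsilon{Ar^2}.$$
Then
$$\varepsilon\le A\le C,\qquad|\bar a|=A(1-|F|),\qquad\Lambda\mu<|F|\le1,\qquad\varepsilon\le\varepsilon/r^2\le C\mu .\tag{3}$$

Complete $\nu$ to an orthonormal basis $\nu,\nu_2,\dots,\nu_d$ such that $K_{yy}(y_*)\nu\in\operatorname{span}(\nu,\nu_2)$. Introduce coordinates $Y=(p,J)$ by
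$$y=y_*+r\Big(p\,\nu+AJ_2\nu_2+\sqrt A\sum_{j\ge3}J_j\nu_j\Big).$$
Let $\tilde K(Y)$ be $K(y)/(Ar^2)$ minus the affine function of $J$ that makes $\tilde K(0)=0$ and $\tilde K_J(0)=0$. Then $\tilde K_p=u_k(y)/(Ar)$ and $\tilde K_{pp}=a_k(y)/A$. We claim that
$$\|\tilde K''\|+\|(\tilde K'')^{-1}\|\le C\qquad\text{for complex }|Y|<\tfrac12 .\tag{4}$$

For $|Y|<1$, property (b) gives $|a_k(y)|\le3A+C|u_k(y)|$. On the slice $p=0$, Taylor's formula and the choice of $\nu_2$ give $|u_k(y)|\le CAr$. Since $\partial_pu_k=ra_k$, Gronwall's inequality extends this bound to $|Y|<1$. Thus $\tilde K_p$ is bounded, and by Cauchy estimates so are its derivatives for $|Y|<\frac12$. The block $\tilde K_{JJ}$ is bounded because $A\le C$. Finally, the matrix of $Y\mapsto y$ is $r\sqrt A$ times a matrix of determinant $\pm1$, so $\det\tilde K''=\det K_{yy}$. This proves (4).

Apply Lemma 3.2 with $\rho=Cr$, where $C$ is large enough that $D_{\rho/2}(y_*)$ contains $\{|Y|<1\}$. At $\lambda=1$, the point $z'=\Psi^{-1}(z_*)$ has coordinates
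$$|Y'|\lesssim\mu,\qquad|\theta'-\theta_*|\lesssim\mu .\tag{5}$$
The integrable part $H_0=K+\varepsilon\lambda^2V$ equals $Ar^2h$ plus an affine function of $J$, where
$$h=\tilde K(Y)+\mu\lambda^2V,\qquad|V-P_k|\lesssim\mu .$$
The reduced orbits are the level curves of $h$ in the $(p,\theta)$ cylinder.

On a family of closed orbits, let $\mathcal A=\frac1{2\pi}\oint p\,d\theta$, and let $E(\mathcal A,J,\lambda)$ be the value of $h$. The actions of Lemma 3.3 are affine functions of $(\mathcal A,J)$. This affine map is independent of $\lambda$, and both it and its inverse are tame. So non-degeneracy may be checked on $E$. We say that $z_*$ *has twist* if $|\det D^2_{\mathcal A,J}E|\ge\varepsilon^C$ on the orbit through $z'$.

**Step 4: Circulation or libration.** Let $\delta_0$ be a small constant, depending on the constant in (4).

*Case $|F|\ge\delta_0$.* Here $\tilde K_p(0)=F$ is bounded away from zero. Hence $h=E$ can be solved for $p$ on a complex ball of fixed radius, and the solution differs by $O(\mu)$ from that of $\tilde K=E$. The orbit through $z'$ is thus a graph with $|p_\theta|\le1$. Moreover, $E=\tilde K(\mathcal A,J)+O(\mu)$ on a complex ball of fixed radius, so $z_*$ has twist by (4). Finally,
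$$2\varepsilon W_k(y_*,\theta_*)\le C\varepsilon A<F^2\varepsilon A/\mu=u^2,$$
so $z_*\notin\mathscr I$.

*Case $|F|<\delta_0$.* Replacing $H$ by $-H$ changes neither the tori nor the islands, so we may assume $\bar a>0$. Put $Q=\tilde K''(0)$; then $Q_{pp}=1+O(F)$. The matrix $S=Q_{JJ}-Q_{Jp}Q_{pJ}/Q_{pp}$ is bounded. Its inverse is a block of $Q^{-1}$, so it is bounded too.

The Morse lemma with parameters gives a substitution $p=\mathsf p(\xi,J,\theta,\lambda)$, holomorphic for $|\xi|,|J|<1/C$ and $|\operatorname{Im}\theta|<s_0/4$, such that
$$h=h_0(J)+\mu\lambda^2v(J,\theta,\lambda)+\tfrac12\xi^2 .$$
Here $h_0(J)$ is the critical value of $\tilde K(\cdot,J)$. Up to $O(\mu)$, the function $\mathsf p$ is the corresponding substitution for $\tilde K$, and $v$ is the value of $V$ at the critical point of $\tilde K(\cdot,J)$. That point is $O(|F|+|J|)$. Using (3), we obtain
$$v-v^0=O(|F|+|J|),\tag{6}$$
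$$\mathsf p_\xi-1,\quad\mathsf p_J+Q_{pJ},\quad h_{YY}-Q,\quad h_0''-S\ =\ O(|F|+|\xi|+|J|).\tag{7}$$

By (5), $h_p(z')=F+O(L^c\mu)$. Since $h_p=\xi/\mathsf p_\xi$, it follows that $\xi(z')=F+O(F^2+L^c\mu)$. Define
$$e'=h(z')-h_0(J'),\qquad e^0=\frac{F^2}{2(1-|F|)}+\mu v^0(\theta_*),\qquad\eta=\frac{\Lambda\mu|F|}4\ge\frac{\Lambda^2\mu^2}4 .$$
By (5) and (6),
$$|e'-e^0|\le C|F|^3+L^c\mu|F| .\tag{8}$$

Since (2) fails, division by $Ar$ gives
$$\Big||F|-\sqrt{2\mu(1-|F|)(\gamma-v^0(\theta_*))_+}\Big|>\Lambda\mu\qquad(\gamma\in\Gamma(w)).$$
Multiplying by the sum of the two terms, we get $|e^0-\mu\gamma|>2\eta$ for all $\gamma\in\Gamma(w)$.

Let $C_0$ be a large constant. If $F^2\le C_0\mu$, the right side of (8) is $o(\eta)$. If $F^2>C_0\mu$, both $e^0$ and $e'$ exceed $\mu\max v^0+F^2/4$, and $F^2/4\ge\eta$. So exactly one of the following holds:

(C) $e'\ge\mu\max v^0+\eta$;

(L) $e'\le\mu\max v^0-\eta$, $F^2\le C_0\mu$, and $|e'-\mu\gamma|\ge\eta$ for all $\gamma\in\Gamma(w)$.

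In both cases, $e'$ and $e^0$ lie on the same side of $\mu\max v^0$. Also $W_k(y_*,\theta_*)=\bar a(\max v^0-v^0(\theta_*))+O(|u|)$, so that
$$\frac{u^2-2\varepsilon W_k(y_*,\theta_*)}{2A^2r^2(1-|F|)}=e^0-\mu\max v^0+O(\mu|F|).$$
Therefore $z_*\in\mathscr I$ if and only if (L) holds.

**Step 5: Circulating points satisfy (A).** Assume (C). By (6), the orbit through $z'$ is a graph over $\theta$, on which
$$\Lambda\mu/2\le\sqrt\eta\le|\xi|\le C(\delta_0+\sqrt\mu).$$
In particular, $|p_\theta|\le C\mu/|\xi|+C\mu\le1$.

To check twist, differentiate $h(p(\theta;\mathcal A,J),J,\theta)=E(\mathcal A,J)$ twice along a straight line in $(\mathcal A,J)$. This gives $\ddot E=h_p\ddot p+h_{YY}\dot Y\cdot\dot Y$. Since $\int\ddot p\,d\theta=0$, we obtain
$$\ddot E=\langle h_{YY}\dot Y\cdot\dot Y\rangle,$$
where $\langle\cdot\rangle$ is the average against the probability measure proportional to $d\theta/h_p$.

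With $e=E-h_0(J)$ we have
$$\dot\xi=\frac{\dot e-\mu v_J\dot J}\xi=\frac{\dot e}\xi+O(|\dot J|/\Lambda),\qquad\dot p=\mathsf p_\xi\dot\xi+\mathsf p_J\dot J .$$
Put $m=\langle\xi^{-2}\rangle\ge1$. By (7),
$$\ddot E=m\dot e^2+S\dot J\cdot\dot J+\big(O(\delta_0)+o(1)\big)\big(m\dot e^2+|\dot J|^2\big).$$
For small $\delta_0$, this form is uniformly non-degenerate in the variables $(\sqrt m\,\dot e,\dot J)$. The Jacobian of $(\mathcal A,J)\mapsto(e,J)$ is $E_{\mathcal A}$, and $|E_{\mathcal A}|\ge\min|h_p|\ge\varepsilon^C$. Hence $z_*$ has twist.

Now assume either (C) or $|F|\ge\delta_0$. Lemma 3.3 and Theorem 3.1 give KAM tori of $H\circ\Psi$ that fill an $\varepsilon^C$-ball about $z'$, up to negligible measure. They are at negligible $C^1$ distance from tori of $H_0$. Because $|p_\theta|\le1$, they are graphs of slope $\lesssim1$ in the coordinates $(y/\rho,x)$. In these coordinates $\Psi$ is within $L^c/\Lambda$ of the identity in $C^1$, so their images are graphs. Thus (A) holds.

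**Step 6: The librating orbits.** Assume (L), and put $U^0=e'-\mu v^0$. This real trigonometric polynomial has no complex critical value in the disc $|\tau|<\eta$. Moreover, $\min U^0\le-\eta$, while $U^0(\theta')\ge-o(\eta)$ by (6). Note also that $\eta\le C\mu$.

Consider the real component of $\{U^0>-\eta\}$ containing $\theta'$. It has length at most $2\pi$. It consists of two monotone end arcs, on which $U^0$ runs between $-\eta$ and $\eta$, and a middle part on which $U^0\ge\eta$.

The polynomial $U^0$ is a covering over the disc $|\tau|<\eta$. So its inverses $\theta_\pm(\tau)$ on the end arcs extend univalently to that disc. By Koebe's distortion theorem, $|d\theta_\pm/d\tau|$ varies by a bounded factor on $|\tau|<\eta/2$, and hence is at most $C/\eta$ there. Thus, for some constant $\delta_1>0$, the maps $\theta_\pm$ send $|\tau|<4\delta_1\eta$ into $|\operatorname{Im}\theta|<s_0/4$.

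Let $\delta$ be a constant much smaller than $\delta_1$. Consider the complex polydisc
$$|e-e'|<\delta\eta,\qquad|J-J'|<\delta\eta/\mu,\qquad|\lambda-1|<\tfrac12,\tag{9}$$
and put $U=e-\mu v(J,\theta,\lambda)$. By (6), $|U-U^0|\le C\delta\eta$. Hence $U=(1+O(\delta))U^0$ on the segment $\{U^0\ge\delta_1\eta\}$ of our component. Near its ends,
$$U(\theta_\pm(\tau))=\tau+O(\delta\eta),\qquad\frac d{d\tau}U(\theta_\pm(\tau))=1+O(\delta)\qquad(|\tau|<2\delta_1\eta).\tag{10}$$

So $U$ has one simple zero near each end. For real parameters, the level curve $h=h_0(J)+\lambda^2e$, that is $\xi^2=2\lambda^2U$, is a contractible simple closed curve. On it, the reduced gradient has modulus at least $\varepsilon^C$. At the centre of (9), the curve passes through $z'$. Thus Lemma 3.3 applies.

**Step 7: Librating points satisfy (B).** Follow the orbit of $z'$ for $3d$ periods of the reduced motion. This time is at most $\varepsilon^{-C}$. In the variables of Lemma 3.3, the linearized flow of $H_0$ grows only linearly, and the perturbation is negligible. So during this time the flows of $H\circ\Psi$ and $H_0$, and their differentials, differ negligibly along the orbit.

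Transport the tangent plane to the torus of $H_0$ at $z'$ by the linearized flow of $H\circ\Psi$. The resulting planes stay negligibly close to the tangent planes of that torus.

Compute $\Theta$ in the coordinates $(y/\rho,x)$. A tangent plane to the torus is the sum of the $x$-directions orthogonal to $k$ and the tangent line to the reduced orbit in the $(y\cdot\nu/\rho,\,x\cdot\nu)$ plane. So $\Theta$ is the angle of this tangent line. The tangent to a simple closed plane curve makes one full turn per circuit, and therefore $|\operatorname{rot}|=6d\pi+o(1)$.

Since $D\Psi$ is the identity up to $o(1)$, the same estimate holds for the image planes along the $H$-orbit of $z_*$. By Lemma 3.4, every Lagrangian plane $\ell$ transported along this piece of orbit satisfies
$$|\operatorname{rot}\ell|>3d\pi .\tag{11}$$
The tangent planes to an invariant Lagrangian graph are transported by the flow and stay transverse to the constant vertical plane. Hence they satisfy $|\operatorname{rot}\ell|<d\pi$. It follows that $z_*\notin\mathscr G_\varepsilon$. This proves (B), and with it Theorem 2.1. ∎

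### 4.2 Proof of Corollary 2.2

By Theorem 2.1, we may integrate over $\mathscr I$ instead of the complement of $\mathscr K_\varepsilon$. By a partition of unity, we may use the coordinates $(u,w)$ of Step 1, now for all $k$.

Put $\kappa_k=\exp(-s_0|k|)$. On $\mathscr I_k$ we have $|u_k|\le C\sqrt{\varepsilon\kappa_k}$. The angle between distinct $k,l\in\mathbb Z^d_*$ has sine at least $1/(|k||l|)$. Hence, on the support of $\chi$, the set $\mathscr I_k\cap\mathscr I_l$ has measure at most $C\varepsilon|k||l|\sqrt{\kappa_k\kappa_l}$. All the overlaps together contribute $O(\varepsilon)$.

Next, $W_k(y,\theta)=W_k(\bar y,\theta)+O(\kappa_k|u|)$. For fixed $(w,x)$, the section of $\mathscr I_k$ therefore differs from the interval $|u|<\sqrt{2\varepsilon W_k(\bar y,k\cdot x)}$ by a set of length $O(\varepsilon\kappa_k)$. The weight $\chi/|\det K_{yy}|$ is Lipschitz, so
$$\int_{\mathscr I_k}\chi\,dy\,dx=\sqrt\varepsilon\iint2\sqrt{2W_k(\bar y,k\cdot x)}\,\frac{\chi(\bar y,x)}{|\det K_{yy}(\bar y)|}\,dw\,dx+O(\varepsilon\kappa_k).$$
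By the coarea formula, $dw/|\det K_{yy}|=d\mathcal H^{d-1}/|K_{yy}\nu_k|$ on $\Sigma_k$. Summing over $k$ proves the first claim. The other two follow by approximating the indicator function of $\mathcal M$ from above and from below. ∎

### 4.3 Proof of Theorem 2.3

**Step 1: The frequencies of a librating orbit.** Let $z_*$ satisfy (L). On the polydisc (9),
$$\mathcal A=\frac1{2\pi}\int\big(\mathsf p(\xi)-\mathsf p(-\xi)\big)\,d\theta,\qquad\xi=\lambda\sqrt{2U},$$
where the integral runs between the two zeros of $U$. As the path, take the real segment $\{U^0\ge\delta_1\eta\}$, continued at each end by the arc along which $U$ goes to zero on a straight line. Then $\mathcal A$ is holomorphic on (9).

By (10) and Koebe's theorem, this path can be matched with the real interval $\{U^0\ge0\}$ in such a way that $d\theta/\sqrt{2U}$ is $1+O(\delta)$ times the positive form $d\theta/\sqrt{2U^0}$. Put $T^0=\frac1\pi\int d\theta/\sqrt{2U^0}$; it lies between two powers of $\varepsilon$.

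Differentiate under the integral sign. By (7), $\mathsf p_\xi=1+O(\delta)$. Also $|U|\le C\mu$, so that $\mathsf p_J(\xi)-\mathsf p_J(-\xi)=O(\mu/\sqrt{|U|})$. We obtain
$$\mathcal A_e=\lambda T,\qquad T=(1+O(\delta))T^0,\qquad|\mathcal A_J|\le C\mu T^0 .$$
Since $E=h_0(J)+\lambda^2e$, the frequencies are
$$E_{\mathcal A}=\frac\lambda T,\qquad E_J=h_0'(J)+B,\qquad B=-\frac{\lambda\mathcal A_J}T=O(\mu).\tag{12}$$

**Step 2: Proof of (ii).** Keep $e$ fixed. By Cauchy estimates on (9), the Jacobian matrix of $(\log E_{\mathcal A},E_J)$ with respect to $(\lambda,J)$, at the centre, is
$$\begin{pmatrix}1+O(\delta)&O(\mu/\eta)\\O(\mu)&S+o(1)\end{pmatrix}.$$
Because $\mu^2/\eta\le4/\Lambda^2$, its determinant is bounded away from zero for small $\delta$. Therefore, in the variables of Lemma 3.3, the $d\times(d+1)$ matrix $\partial_{I,\lambda}\partial_IH_0$ has a $d\times d$ minor of modulus at least $\varepsilon^C$.

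Regard $\lambda$ as a new action, with conjugate angle $\psi$. For $\beta\in\{0,1\}$, consider
$$H_0(I,\lambda)+\tfrac\beta2(\lambda-1)^2+R(I,\varphi,\lambda).$$
Let $M_\beta$ be the Hessian of its integrable part, and let $M=\partial_I^2H_0$. Then $\det M_1-\det M_0=\det M$. By Jacobi's identity for the minors of the adjugate, the square of each $d\times d$ minor of the first $d$ rows of $M_0$ is a combination of $\det M$ and $\det M_0$, with coefficients at most $\varepsilon^{-C}$. Hence $|\det M_\beta|\ge\varepsilon^{C}$ for at least one $\beta$.

Apply Theorem 3.1 in dimension $d+1$. On each resulting torus, the first integral $\lambda$ is constant. The torus is a Lagrangian graph, so $\partial_\psi I=\partial_\varphi\lambda=0$. It is therefore the product of the $\psi$-circle with an invariant Lagrangian graph $I=I(\varphi)$. The $\psi$-rotations commute with the Diophantine flow, so they are translations in its linearizing coordinates. The quotient flow is thus linear and Diophantine, and the graph gives a KAM torus of $K+\varepsilon\lambda^2P$.

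We conclude that the set
$$\{(z,\lambda):\ |z-z_*|<\varepsilon^C,\ |\lambda-1|<\varepsilon^C,\ z\notin\mathscr T_{\lambda^2\varepsilon}\}$$
has negligible measure. The same holds at the other non-exceptional points, since twist persists there for $|\lambda-1|<\varepsilon^C$.

Cover the non-exceptional points by $\varepsilon^{-C'}$ such balls, and apply Fubini's theorem and Chebyshev's inequality. For all $|\lambda-1|<\varepsilon^C$ outside a set of negligible measure, we get $\operatorname{meas}(\mathcal M\setminus\mathscr T_{\lambda^2\varepsilon})\lesssim\Lambda\varepsilon$. Finally, cover each dyadic interval $[t/2,t]$ by $t^{-C'}$ such intervals of values $\lambda^2\varepsilon$. This proves (ii).

**Step 3: Proof of (i).** Write $u=\sqrt\varepsilon\,\upsilon$. As in §4.2, the island $\mathscr I_k$ is, up to measure $O(\varepsilon\kappa_k)$, the set of points with $(w,\upsilon,x)$ in
$$\mathcal O_k=\{\upsilon^2<2W_k(\bar y,k\cdot x)\}.$$
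The measures of the sets $\mathcal O_k$ are summable.

Take a point of $\mathcal O_k$, say with $\bar a>0$. Put
$$\mathsf e=\frac{\upsilon^2}{2\bar a}+P_k(\bar y,k\cdot x),\qquad\mathsf T(\mathsf e)=\frac1\pi\int\frac{d\theta}{\sqrt{2(\mathsf e-P_k(\bar y,\theta))}},$$
where the integral is over the component of $\{P_k(\bar y,\cdot)<\mathsf e\}$ containing $k\cdot x$.

For fixed $w$, the components with non-critical endpoints form finitely many one-parameter families. On each family, $\mathsf T$ is analytic. At the upper end of the family an endpoint reaches a critical point, so $\mathsf T\to\infty$ by Fatou's lemma. Thus $\mathsf T$ is not constant. Consequently, on an open subset of $\mathcal O_k$ of full measure, the endpoints are non-critical and $\mathsf T'(\mathsf e)\ne0$.

Fix finitely many $k$, and a compact subset of each of these open sets. Uniformly for the non-exceptional points in them, $\mu\to0$, $|F|\le C\sqrt\mu$ and $e'/\mu\to\mathsf e$. By (6), $v-P_k(\bar y,\cdot)\to0$ for $|J|\le\mu^{1/4}$.

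Take $\lambda=1$, $|J|\le\mu^{1/4}$, and $e/\mu$ in a small fixed complex disc about $\mathsf e$. The integrals of Step 1 give $\sqrt\mu\,T=\mathsf T(e/\mu)+o(1)$ and $B=O(\mu)$ there. By (12), the Jacobian matrix of $(\log E_{\mathcal A},E_J)$ with respect to $(e/\mu,J)$ is
$$\begin{pmatrix}-\mathsf T'/\mathsf T+o(1)&O(\mu^{-1/4})\\O(\mu)&S+o(1)\end{pmatrix}.$$
So these points have twist for small $\varepsilon$. By Theorem 3.1 and the covering argument, they lie in $\mathscr T_\varepsilon$ up to negligible measure.

The rest of $\mathscr I$ has measure at most $\sigma\sqrt\varepsilon+O(\varepsilon L^c)$, where $\sigma$ can be made arbitrarily small by enlarging the compact sets and the number of resonances. Together with Theorem 2.1, this proves (i).

**Step 4: Proof of (iii).** The map $y\mapsto\lambda y$ sends the KAM tori of $K+\varepsilon P$ to those of $K+\lambda^2\varepsilon P$. Apply (ii) to a compact neighbourhood of $\mathfrak D$ inside a domain $\mathscr D'\Subset\mathscr D$. For every small $\varepsilon$, there is $\lambda$ with $|\lambda-1|<\varepsilon$ and $\lambda^2\varepsilon\notin\mathcal E$. Scaling back gives the claim, after increasing $c$. ∎

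### 4.4 Proof of Theorem 2.4

The only harmonics of $P$ are $\pm(1,0)$ and $\pm(0,1)$, and $a_k=0$ for these vectors. Hence $\mathscr I=\emptyset$ and $\mathfrak m=0$.

Let $B=B_{1/10}((1,1))$. Let $n(\varepsilon)$ be the measure of the set of points of $B\times\mathbb T^2$ that lie on no invariant $C^1$ Lagrangian graph in $\mathbb R^2\times\mathbb T^2$. We first show that, for some $\varepsilon_1>0$,
$$n(\varepsilon)\ge\varepsilon/C\qquad(0<\varepsilon<\varepsilon_1).\tag{13}$$

Near $\overline B$, the function $\mathsf S=\sin x_1/y_2+\sin x_2/y_1$ solves $\omega\cdot\mathsf S_x=P$. Its time-$\varepsilon$ map $\Phi$, with the appropriate sign, gives $H\circ\Phi=K+\varepsilon^2P'$, where
$$P'=\pm\tfrac12\,(y_1^{-2}+y_2^{-2})\sin x_1\sin x_2+O(\varepsilon)$$
on a fixed complex neighbourhood.

The resonance $k=(1,-1)$ passes through $(1,1)$. On it $a_k=-1$, and the corresponding harmonic of $P'$ is bounded away from zero. So the islands of $K+\varepsilon^2P'$ over $B_{1/20}((1,1))$ have measure at least $\varepsilon/C$. The proof of Theorem 2.1 is uniform in the perturbation. It shows that all their points, except for a set of measure $\varepsilon^2L^c$, satisfy (11).

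Suppose that the image under $\Phi$ of such a point lies on an invariant Lagrangian graph of $H$. Pull back its tangent planes by $\Phi$ along the piece of orbit used in (11). They are transverse to the pull-backs of the vertical plane. The latter are $O(\varepsilon)$-close to the vertical plane, hence transverse to the constant horizontal plane. Rescaling $y$ preserves these transversalities. Two applications of Lemma 3.4 give $|\operatorname{rot}\ell|<2d\pi$, which contradicts (11). Since $\Phi$ preserves measure, (13) follows.

Now substitute $y=2^{-j}y'$. This changes $\varepsilon$ into $4^j\varepsilon$, preserves invariant graphs, and multiplies measures by $4^{-j}$. By (13), the points of $(2^{-j}B)\times\mathbb T^2$ that lie on no invariant Lagrangian graph have measure
$$4^{-j}n(4^j\varepsilon)\ge\varepsilon/C\qquad\text{whenever }4^j\varepsilon<\varepsilon_1 .$$
The discs $2^{-j}B$ are disjoint, and they lie in $\mathfrak D$ for large $j$. There are at least $L/C$ admissible values of $j$, and summing over them proves the theorem. ∎
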